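\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathcal{S}}
\newcommand{\frD}{\mathfrak{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Maximum-norm stability of the $L^2$-projection onto splines]{Optimal maximum-norm stability\\ of the $L^2$-projection onto splines}
\author{Claude}
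\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $L^2$-projection onto splines of order $k$ with arbitrary knots has norm at most $Ck$ on $L^\infty$, with an absolute constant $C$.
This settles a conjecture of Shadrin~\cite{Sha01}, who showed that the supremum of these norms over all knot sequences is finite and at least $2k-1$.
The earlier upper bounds grow at least exponentially in $k$.
The proof applies Laguerre's polar derivative, which agrees up to a factor with the one-dimensional decomposition operator used by Diening, Lingert and Tscherpel~\cite{DLT26} for Lagrange elements, to smooth splines, with its pole in the complex plane.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}

Bounds for least-squares spline approximation in the maximum norm enter the theory of orthonormal spline bases~\cite{Cie63,PS14}, the analysis of Galerkin methods~\cite{DDW75} and the convergence theory of spline interpolation~\cite{dB68}.
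For local refinement such bounds should not depend on the knots.
For approximation of high order one also needs to know how they depend on the degree.

Let $\Pi$ be the $L^2$-projection onto the splines of order $k$, that is, of degree $k-1$, on a bounded interval.
The quantity of interest is
\begin{align}\label{def:Lambda}
  \Lambda_k \coloneqq \sup\, \norm{\Pi}_{L^\infty\to L^\infty},
\end{align}
where the supremum runs over all finite knot sequences.

De Boor conjectured in~\cite{dB73} that $\Lambda_k$ is finite for every $k$.
This had been shown for $k=2$ by Ciesielski~\cite{Cie63} and for $k=3$ in~\cite{dB68}.
For general $k$ the first results required conditions on the knots, such as quasi-uniformity~\cite{DDW75,dB76} or geometric spacing~\cite{Hol81}.
The conjecture was proved by Shadrin~\cite{Sha01}, and von Golitschek~\cite{Gol14} later shortened the proof.

Shadrin also proved that $\Lambda_k\geq 2k-1$, and he conjectured that $k$ is the true order of $\Lambda_k$; see~\cite{Sha01} and the discussion in~\cite{Fou06}.
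The proofs in~\cite{Sha01,Gol14} estimate the inverse of the B-spline Gram matrix.
The norm of this inverse is exponentially large in $k$ even when there are no interior knots, so this route cannot give a polynomial bound.
Foucart~\cite{Fou06} found the exact order $\sqrt{k}$ for splines that are only continuous or once continuously differentiable.
For splines of full smoothness with arbitrary knots we know of no earlier subexponential bound.

For Lagrange finite elements there is a method that avoids any basis.
It was developed in~\cite{BY14,DST21} and extended to hybrid meshes in~\cite{DLT26}.
A \emph{decomposition operator}, which lowers the degree by one, gives decay estimates in $L^2$ that are robust in the degree, and these lead to stability in $L^p$.
The method uses multiplication by hat functions, which destroys smoothness, and it needs a bound on the mesh grading.

We also pass through decay estimates in $L^2$, but without hat functions and without grading.
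This gives the following results, in which $C$ is an absolute constant.
\begin{itemize}
\item
We prove Shadrin's conjecture: for all $k\geq1$ one has
\begin{align*}
  2k-1\leq \Lambda_k\leq Ck,
\end{align*}
see Theorem~\ref{thm:stability}.
Multiple knots are allowed.
The argument does not use the finiteness of $\Lambda_k$, so it also gives a new proof of de Boor's conjecture.
\item
The kernel $v_x$ of $\Pi$ at a point $x$ satisfies $\int\abs{x-y}\,v_x(y)^2\dd y\leq Ck$, see Remark~\ref{rem:kernel}.
\item
We deduce bounds in $L^p$, for tensor product splines and for complete spline interpolation, see Corollary~\ref{cor:stability}.
\end{itemize}

\emph{Strategy and outline.}
The task is to bound the $L^1$-norm of the kernel $v_x$.
Section~\ref{sec:splines} introduces the kernel and its primitives, which play the role of the null splines in~\cite{Sha01}.
There we use total positivity to bound products of primitives and derivatives of $v_x$, and we deduce that the one-sided moments of $v_x$ are small.
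In Section~\ref{sec:decomp} we apply Laguerre's polar derivative with a pole on the imaginary axis.
This gives a family of quadratic identities which couple the two sides of $x$.
By the moment bounds the coupling is weak, and in Section~\ref{sec:separation} a Wiener--Hopf argument separates the two sides.
In Section~\ref{sec:decay} we show that the tail of $\int\abs{x-y}\,v_x^2\dd y$ drops by a fixed factor within $O(k)$ dyadic scales on which the kernel oscillates.
The remaining scales are handled by counting zeros, and the stability results follow in Section~\ref{sec:stab-res}.

\emph{Extensions and limitations.}
Our constant $C$ is large, and we do not decide whether $\Lambda_k=2k-1$.
If all knots have multiplicity $\nu$, the smaller order $k/\sqrt{\nu}$ is expected~\cite{Sha01,Fou06}.
Our bound holds in this case, but it does not improve with~$\nu$.
In several variables the results are restricted to tensor product meshes.


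\section{Splines and reproducing kernels}
\label{sec:splines}

This section fixes the setting and collects the properties of the kernel that follow from oscillation arguments.
Throughout, $a\lesssim b$ means that $a\leq Cb$ with an \emph{absolute} constant $C$.

\subsection{Spline spaces}
\label{sec:spaces}

Let $I=[\alpha,\beta]$ and let $\alpha<t_1<\dots<t_n<\beta$ be the knots, where $n\geq0$.
The space of splines of order $k$ on $I$ is
\begin{align*}
  \Sp_k\coloneqq \operatorname{span}\{1,y,\dots,y^{k-1},(y-t_1)_+^{k-1},\dots,(y-t_n)_+^{k-1}\}\subset W^{k-1,\infty}(I).
\end{align*}
Until Section~\ref{sec:stab-res} we assume that $k\geq2$ and that the knots are simple, as above.

For $s\in\Sp_k$ the step function $s^{(k-1)}$ has at most $n$ sign changes.
Hence, by Rolle's theorem, $s$ has at most $n+k-1$ sign changes.

\subsection{Reproducing kernel}
\label{sec:kernel}

For $x\in I$ let $v_x\in\Sp_k$ be defined by $\int_I v_x s\dd y=s(x)$ for all $s\in\Sp_k$.
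Then $(\Pi u)(x)=\int_I v_xu\dd y$, the map $x\mapsto v_x$ is continuous, and
\begin{align}\label{eq:lebesgue}
  \norm{\Pi}_{L^\infty\to L^\infty}=\sup_{x\in I}\norm{v_x}_1.
\end{align}
We fix an interior point $x$ that is not a knot, write $v\coloneqq v_x$, and extend $v$ by zero to $\R$.
Note that $v(x)=\norm{v}_2^2>0$.
An affine change of variables leaves $\norm{v}_1$ unchanged, so we may assume that
\begin{align}\label{eq:normal}
  x=0,\qquad v(0)=\norm{v}_2^2=1.
\end{align}

Suppose that $v$ vanishes on a knot interval with left end point $t_j>0$.
Then $v\one_{(t_j,\beta]}$ belongs to $\Sp_k$ and vanishes at $0$.
It is therefore orthogonal to $v$, and so it is zero.
In this case $v$ is also the kernel for the interval $[\alpha,t_j]$.
The same applies to the left of $0$.
After shrinking $I$ we may thus assume that $v$ has only finitely many zeros in $I$.

We define the primitives of $\delta_0-v$ by
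\begin{align}\label{def:Fl}
  F_l(y)\coloneqq\frac{y^l}{l!}\one_{\{y>0\}}-\int_{-\infty}^y\frac{(y-t)^l}{l!}\,v(t)\dd t
  \quad\text{for } 0\leq l\leq k-1,
  \qquad g\coloneqq F_0.
\end{align}
They satisfy $F_l'=F_{l-1}$ for $l\geq1$.
The function $g$ jumps by $1$ at $0$, and $g'=-v$ elsewhere.
Here and below, derivatives of functions with a jump at $0$ are taken on $\R\setminus\{0\}$.
Since $v$ reproduces polynomials, all $F_l$ vanish outside $(\alpha,\beta)$.
Since $v$ reproduces $(t_j-\cdot)_+^{k-1}$, the function $F_{k-1}$ vanishes at every knot.

\begin{lemma}[oscillation]\label{lem:oscillation}
If $g$ has no zero in an open interval $J\subset(0,\infty)$, then $\int_J\abs{v}\dd y\leq 3\sup_J\abs{g}$.
\end{lemma}

\begin{proof}
The function $F_{k-1}$ has at least $n+2$ zeros in $I$.
All $F_l$ vanish at $\alpha$ and $\beta$, so by Rolle's theorem $F_1$ has at least $n+k$ zeros in $I$.
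The function $g$ has finitely many zeros in $I$, and it takes both signs between any two zeros of $F_1$.
Hence each of the corresponding $n+k-1$ open intervals contains a zero of $g$ or the point $0$.
Counting $\alpha$ and $\beta$, we find at least $n+k$ zeros of $g$ in $I\setminus\{0\}$.

The zeros of $g$ in $I\setminus\{0\}$ divide $I$ into at least $n+k-1$ gaps.
On each gap except the one containing $0$, the function $v$ has integral zero and therefore changes sign.
Since $v$ has at most $n+k-1$ sign changes in total, no gap contains more than two of them.
The interval $J$ lies in one gap.
Thus on $J$ the function $g$ has one sign and at most three monotone pieces, which proves the claim.
\end{proof}

\subsection{Total positivity}
\label{sec:TP}

A matrix is \emph{totally nonnegative} if all its minors are nonnegative.
We begin with a classical property of splines, cf.~\cite{Kar68}.
Let $y\in(\alpha,\beta)$ not be a knot, and let $\mu$ be the sum of the Lebesgue measure on $I$ and a finite positive measure.
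Every $s\in\Sp_k$ has a unique representation
\begin{align}\label{eq:rep}
  s(t)=\sum_{i=0}^{k-1}\xi_i(t-y)^i+\sum_{t_j>y}c_j(t-t_j)_+^{k-1}+\sum_{t_j<y}c_j(t_j-t)_+^{k-1}.
\end{align}
Define symmetric positive definite matrices $M_\pm\in\R^{k\times k}$, indexed by $0,\dots,k-1$, by
\begin{align}\label{def:M}
  \xi^\top M_+\xi\coloneqq\min_c\int_{(y,\beta]}s^2\dd\mu,\qquad
  \xi^\top M_-\xi\coloneqq\min_c\int_{[\alpha,y)}s^2\dd\mu.
\end{align}
The two minimisations involve disjoint sets of coefficients $c_j$.

\begin{lemma}\label{lem:TN}
The matrices $M_+$ and $M_-^{-1}$ are totally nonnegative.
\end{lemma}

\begin{proof}
Let $u_1,u_2,\dots$ be the functions $1,t-y,\dots,(t-y)^{k-1}$, followed by the $(t-t_j)_+^{k-1}$ with $t_j>y$ in increasing order.
We claim that $\det(u_{i_p}(\tau_q))_{p,q}\geq0$ whenever $i_1<i_2<\dots$ and $y<\tau_1<\tau_2<\dots$.

To see this, subtract from each column the preceding one and use induction on $k$.
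For $k=1$ the $u_i$ are step functions, and the determinant is $0$ or $1$.
The system of order $k+1$ consists of the constant $1$ and of positive multiples of the primitives $\int_y^t u_i$ of the system of order $k$.
If the constant is not selected, we obtain a positive multiple of $\det(\int_{\tau_{q-1}}^{\tau_q}u_{i_p}\dd t)_{p,q}$ with $\tau_0=y$.
If it is selected, expansion along its row gives a determinant of the same form.
Such a determinant is an integral of determinants of order-$k$ functions at increasing points, and the claim follows.

By the continuous Cauchy--Binet formula, the Gram matrix $G$ of the $u_i$ in $L^2((y,\beta],\mu)$ is totally nonnegative.
The matrix $M_+$ is the Schur complement of the trailing block $G_{\mathcal{T},\mathcal{T}}$ that belongs to the knots.
Its minors are $\det G_{\mathcal{I}\cup\mathcal{T},\mathcal{J}\cup\mathcal{T}}/\det G_{\mathcal{T},\mathcal{T}}\geq0$.

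By reflection $\Sigma M_-\Sigma$ is totally nonnegative, where $\Sigma\coloneqq\diag(1,-1,1,\dots)$.
Jacobi's formula for the minors of an inverse shows that $M_-^{-1}$ is totally nonnegative.
\end{proof}

The block matrix in the next proof is familiar from the theory of determinantal point processes, see~\cite{BR05}.

\begin{lemma}\label{lem:matrix}
Let $X$ and $Y$ be symmetric, positive definite and totally nonnegative matrices of the same size.
Then for every index $l$ one has
\begin{align*}
  \big[(X+Y^{-1})^{-1}\big]_{ll}\,\big[(X^{-1}+Y)^{-1}\big]_{ll}\leq\tfrac14.
\end{align*}
\end{lemma}

\begin{proof}
Denote the two factors by $\kappa_1$ and $\kappa_2$, and let $E$ be the identity matrix of the appropriate size.
We consider
\begin{align*}
  L\coloneqq\begin{pmatrix}0&X\\-Y&0\end{pmatrix},\qquad
  (E+L)^{-1}=\begin{pmatrix}(E+XY)^{-1}&-(X^{-1}+Y)^{-1}\\(X+Y^{-1})^{-1}&(E+YX)^{-1}\end{pmatrix}.
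\end{align*}
Each principal minor of $L$ is zero or of the form $\det X_{\mathcal{I},\mathcal{J}}\det Y_{\mathcal{J},\mathcal{I}}\geq0$.
Let $E_{s,t}$ be the identity matrix with the $l$-th diagonal entry of the first block replaced by $s$ and that of the second block by $t$.
Then $\det(E_{s,t}+L)$ is a polynomial in $s,t$ with nonnegative coefficients, and $\det(E+L)\geq1$.

The diagonal blocks of $(E+L)^{-1}$ are transposes of each other, so they have the same $l$-th diagonal entry $\gamma$.
The determinant formula for a perturbation of rank two gives
\begin{align*}
  \frac{\det(E_{s,t}+L)}{\det(E+L)}
  =\big(1+(s-1)\gamma\big)\big(1+(t-1)\gamma\big)+(s-1)(t-1)\kappa_1\kappa_2.
\end{align*}
The coefficient of $s^1t^0$ is $\gamma(1-\gamma)-\kappa_1\kappa_2$.
Hence $\kappa_1\kappa_2\leq\gamma(1-\gamma)\leq\frac14$.
\end{proof}

\begin{proposition}[product estimate]\label{pro:product}
For $0\leq l\leq k-1$ one has
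\begin{align}\label{eq:product}
  \abs{F_l\,v^{(l)}}\leq1\qquad\text{almost everywhere in } I.
\end{align}
In particular, $\abs{g(0\pm)}\leq1$, and $\abs{g(y)}\leq1+\sqrt{\abs{y}}$ for all $y\neq0$.
\end{proposition}

\begin{proof}
Let $\mu$ be the Lebesgue measure on $I$ plus $\delta_0$.
Set $f(0)\coloneqq1$ and $f\coloneqq-v$ elsewhere.
Then $f$ is orthogonal to $\Sp_k$ in $L^2(\mu)$, and by~\eqref{eq:normal} both $f$ and $v$ have squared norm $2$ in $L^2(\mu)$.

Let $y\in(\alpha,\beta)$ be neither $0$ nor a knot.
Let $\xi$ be the coefficient vector of $v$ in~\eqref{eq:rep}.
By~\eqref{def:M} we have $\xi^\top(M_++M_-)\xi\leq2$, and thus
\begin{align*}
  \big(v^{(l)}(y)/l!\big)^2=\xi_l^2\leq2\,\big[(M_++M_-)^{-1}\big]_{ll}.
\end{align*}
Let $h(t)\coloneqq(t-y)^l\one_{\{t>y\}}$.
By~\eqref{def:Fl} and the orthogonality of $f$ to $(\cdot-y)^l$ we have $l!\,\abs{F_l(y)}=\abs{\int fh\dd\mu}$.
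With the unit vector $e_l$ it follows that
\begin{align*}
  \big(l!\,F_l(y)\big)^2
  &\leq2\min_{s\in\Sp_k}\norm{h-s}_{L^2(\mu)}^2
  =2\min_{\zeta\in\R^k}\big((e_l-\zeta)^\top M_+(e_l-\zeta)+\zeta^\top M_-\zeta\big)\\
  &=2\,\big[(M_+^{-1}+M_-^{-1})^{-1}\big]_{ll}.
\end{align*}
We multiply the two estimates and apply Lemmas~\ref{lem:TN} and~\ref{lem:matrix} with $X=M_+$ and $Y=M_-^{-1}$.
This proves~\eqref{eq:product}.
For $l=0$ and $y\to0\pm$ we get $\abs{g(0\pm)}\leq1$.
The last claim follows from $g'=-v$ and $\norm{v}_2=1$.
\end{proof}

\subsection{Moment estimate}
\label{sec:moments}

For $1\leq l\leq k-1$ we have $\int t^lv\dd t=0$, so $F_l(0)$ is a one-sided moment of the kernel:
\begin{align}\label{eq:moment}
  F_l(0)=\frac{(-1)^l}{l!}\int_0^\infty t^l\,v(t)\dd t.
\end{align}
We use~\eqref{eq:product} to show that $F_l(0)$ grows at most geometrically in $l$.
In this subsection $\norm{\cdot}_J$ is the norm of $L^\infty(J)$.

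\begin{lemma}\label{lem:large-derivative}
If $1\leq r\leq k-1$ and $J\coloneqq[-4r,4r]\subset I$, then $\norm{v^{(r)}}_J\geq33^{-r}$.
\end{lemma}

\begin{proof}
Let $p$ be the Taylor polynomial of $v$ at $0$ of degree $r-1$.
The Legendre polynomials satisfy $(j+\frac12)P_j(0)^2\leq1$.
Expanding $p$ in them gives $1=p(0)^2\leq\frac{r}{4r}\norm{p}_{L^2(J)}^2$.
Since $\norm{v}_2=1$, it follows that
\begin{align*}
  1\leq\norm{v-p}_{L^2(J)}\leq\sqrt{8r}\,\frac{(4r)^r}{r!}\norm{v^{(r)}}_J\leq(12e)^r\norm{v^{(r)}}_J.
\end{align*}
As $12e<33$, this proves the claim.
\end{proof}

\begin{lemma}\label{lem:polynomial}
Let $r\geq1$, $\lambda>0$, $R\coloneqq\lambda r$, $J\coloneqq[-R,R]$ and $\chi(t)\coloneqq(1-t^2/R^2)^r$.
There is an absolute constant $C_1$ such that every real polynomial $q$ of degree at most $r$ satisfies
\begin{align*}
  \norm{q}_J^2\leq\frac{C_1^r}{R}\int_Jq^2\chi\dd t,\qquad
  \norm{(q\chi)^{(i)}}_J\leq C_1^r\lambda^{-i}\norm{q}_J\quad\text{for } 0\leq i\leq r.
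\end{align*}
\end{lemma}

\begin{proof}
By Bernstein's lemma, a polynomial of degree $m$ that is bounded by $1$ on $[-1,1]$ is bounded by $5^m$ at all complex points within distance $1$ of $[-1,1]$.
With $J'\coloneqq[-R/2,R/2]$ this gives $\norm{q}_J\leq5^r\norm{q}_{J'}$.
Moreover, $\norm{q}_{J'}^2\leq(r+1)^2R^{-1}\int_{J'}q^2\dd t$ by Legendre expansion, and $\chi\geq(3/4)^r$ on $J'$.
This proves the first estimate.
Bernstein's lemma and Cauchy's inequality give $\norm{(q\chi)^{(i)}}_J\leq i!\,R^{-i}5^{3r}\norm{q}_J$.
The second estimate follows, since $i!\leq r^i$.
\end{proof}

\begin{proposition}[moment estimate]\label{pro:moments}
There is an absolute constant $B\geq1$ such that $\abs{F_l(0)}\leq B^l$ for $1\leq l\leq k-1$.
\end{proposition}

\begin{proof}
Let $A_r$ be the maximum of $1$ and of all $\abs{F_m(0)}$ with $1\leq m\leq\min\{r,k-1\}$.
There is a point $y\in[-4,4]$ with $\abs{F_1(y)}\leq34$.
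Indeed, either this interval contains an end point of $I$, or Lemma~\ref{lem:large-derivative} and~\eqref{eq:product} apply.
Since $\abs{g}\leq3$ on $[-4,4]$, we get $A_1\leq46$.
We shall prove that
\begin{align}\label{eq:doubling}
  A_{2r}\leq C^rA_r\qquad\text{for } 1\leq r<k-1
\end{align}
with an absolute constant $C\geq1$.
Iteration over $r=1,2,4,\dots$ then gives $A_l\leq46\,C^{2l}$, as claimed.

\textit{Step 1 (reduction):}
Let $l\coloneqq\min\{2r,k-1\}$, $R\coloneqq\lambda r$ and $J\coloneqq[-R,R]$, where $\lambda\geq4$ is an absolute constant that is fixed in Step~4.
By Proposition~\ref{pro:product} we have $\norm{g}_J\leq1+\sqrt R$.
If $J\not\subset I$, then all $F_m$ vanish at a common point of $J$.
Taylor's formula then gives $\abs{F_m(0)}\leq(1+\sqrt R)e^R$ for all $m\geq1$, and~\eqref{eq:doubling} follows.
So let $J\subset I$, and set
\begin{align*}
  \mathcal{A}\coloneqq\max_{0\leq m\leq r}\lambda^{-m}\norm{F_m}_J,\qquad
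  \mathcal{B}\coloneqq\max_{0\leq m\leq l}\lambda^{-m}\norm{F_m}_J.
\end{align*}
Taylor expansion at $0$ shows that $\mathcal{A}\leq(1+\sqrt R)e^RA_r$.
Also, $A_{2r}\leq\lambda^{2r}\max\{1,\mathcal{B}\}$.
It therefore suffices to show that $\mathcal{B}\leq\max\{1,e^{2r}\mathcal{A}\}$.
Assume that this fails.

\textit{Step 2 (some primitive is large at each point):}
Let $y\in J$ and $r<m\leq l$.
Taylor expansion at $y$ gives
\begin{align*}
  \norm{F_m}_J\leq\sum_{i=0}^{m-r-1}\abs{F_{m-i}(y)}\frac{(2\lambda r)^i}{i!}+\norm{F_r}_J\frac{(2\lambda r)^{m-r}}{(m-r)!}.
\end{align*}
Thus $\mathcal{B}\leq e^{2r}\max\{\mathcal{A},\max_{r<j\leq l}\lambda^{-j}\abs{F_j(y)}\}$.
Since $\mathcal{B}>e^{2r}\mathcal{A}$, there is an index $j$, depending on $y$, such that
\begin{align}\label{eq:Fj-large}
  r<j\leq l\qquad\text{and}\qquad\abs{F_j(y)}\geq e^{-2r}\lambda^j\mathcal{B}.
\end{align}

\textit{Step 3 (products are almost polynomials):}
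For $r<j\leq l$ let $h\coloneqq F_jv^{(r)}$.
By Leibniz' rule and~\eqref{eq:product} we have
\begin{align*}
  \abs{h^{(j-r)}}=\bigg|\sum_{i=0}^{j-r}\binom{j-r}{i}F_{j-i}\,v^{(j-i)}\bigg|\leq2^{j-r}.
\end{align*}
Hence the Taylor polynomial $q$ of $h$ at $0$ of degree $j-r-1<r$ satisfies
\begin{align}\label{eq:h-q}
  \norm{h-q}_J\leq\frac{(2R)^{j-r}}{(j-r)!}\leq e^{2r}\lambda^{j-r}.
\end{align}
Let $\chi$ be as in Lemma~\ref{lem:polynomial}.
It vanishes to order $r$ at $\pm R$, so we may integrate by parts $r$ times.
Using Leibniz' rule, Lemma~\ref{lem:polynomial} and $\int_J\abs{v}\dd t\leq\sqrt{2R}\leq R$, we obtain
\begin{align*}
  \bigg|\int_Jhq\chi\dd t\bigg|=\bigg|\int_Jv\,(F_jq\chi)^{(r)}\dd t\bigg|
  \leq R\,(2C_1)^r\lambda^{j-r}\mathcal{B}\,\norm{q}_J.
\end{align*}
Together with~\eqref{eq:h-q} and the first estimate of Lemma~\ref{lem:polynomial} this gives
\begin{align*}
  \norm{q}_J\leq C_1^r\big((2C_1)^r\mathcal{B}+2e^{2r}\big)\lambda^{j-r}.
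\end{align*}
Since $\mathcal{B}>1$, there is an absolute constant $C_2$, independent of $\lambda$, with
\begin{align}\label{eq:h-bound}
  \norm{F_jv^{(r)}}_J\leq C_2^r\lambda^{j-r}\mathcal{B}\qquad\text{for all } r<j\leq l.
\end{align}

\textit{Step 4 (contradiction):}
By~\eqref{eq:Fj-large} and~\eqref{eq:h-bound} we have $\abs{v^{(r)}(y)}\leq(e^2C_2/\lambda)^r$ for every $y\in J$.
For $\lambda\coloneqq4+33e^2C_2$ this contradicts Lemma~\ref{lem:large-derivative}.
\end{proof}


\section{\texorpdfstring{Stability of the $L^2$-projection}{Stability of the L2-projection}}
\label{sec:stab}

We keep the normalised kernel $v$ of Section~\ref{sec:kernel} and turn to the estimate $\norm{v}_1\lesssim k$.

\subsection{Decomposition operator}
\label{sec:decomp}

The one-dimensional decomposition operators in~\cite{DST21,DLT26} act on polynomials of degree $K$.
In barycentric coordinates they are given by $\lambda_0^{i_0}\lambda_1^{i_1}\mapsto\frac{i_j}{K}\lambda_0^{i_0}\lambda_1^{i_1}/\lambda_j$, where $i_0+i_1=K$ and $j\in\{0,1\}$.
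If $z$ is the vertex with $\lambda_j(z)=1$, this operator equals
\begin{align*}
  \frD_zs\coloneqq s+\tfrac1K(z-y)s',
\end{align*}
which is Laguerre's polar derivative up to a factor.
In this form it makes sense for splines and for complex $z$.
We take $K=k-1$ and $w=1/z$, and we work with the multiple $D_w\coloneqq(k-1)w\,\frD_{1/w}$, that is,
\begin{align}\label{def:Dw}
  D_ws=(1-wy)s'+(k-1)ws=(1-wy)^k\big((1-wy)^{1-k}s\big)'.
\end{align}

\begin{lemma}\label{lem:onto}
For $w\in\ii\R$ the operator $D_w$ maps the complexification of $\Sp_k$ onto that of $\Sp_{k-1}$.
\end{lemma}

\begin{proof}
For real $t$ we have $D_w(y-t)^{k-1}=(k-1)(1-wt)(y-t)^{k-2}$, and the same formula holds for truncated powers.
Since $1-wt\neq0$, the claim follows.
\end{proof}

Let $\R_+\coloneqq(0,\infty)$ and $\R_-\coloneqq(-\infty,0)$.
On $\R_\pm$ we define
\begin{align}\label{def:V}
  V_w(y)\coloneqq(1-wy)^{-k}\bigg(g(0\pm)-\int_0^y(1-wt)^{k-1}v(t)\dd t\bigg),\qquad
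  W_w\coloneqq yV_w'+kV_w.
\end{align}
Then $V_0=g$, and
\begin{align}\label{eq:ODE}
  V_w'-g'=wW_w,\qquad V_w(0\pm)=g(0\pm).
\end{align}
The main objects are the two functions
\begin{align}\label{def:m}
  m_\pm(w)\coloneqq\int_{\R_\pm}W_w\,g'\dd y.
\end{align}
Since $g'$ is supported in $[\alpha,\beta]$, the function $m_+$ is holomorphic on $\C\setminus[1/\beta,\infty)$, and $m_-$ is holomorphic on $\C\setminus(-\infty,1/\alpha]$.
Finally, we set
\begin{align*}
  c(w)\coloneqq\int_0^\infty(1-wt)^{k-1}v(t)\dd t,\qquad\rho\coloneqq\frac1{2Bk}.
\end{align*}
By~\eqref{eq:moment} and Proposition~\ref{pro:moments} we have
\begin{align}\label{eq:c-bound}
  \abs{c(w)-c(0)}\leq\sum_{l=1}^{k-1}(k\abs{w})^l\abs{F_l(0)}\leq2Bk\abs{w}\qquad\text{for }\abs{w}\leq\rho.
\end{align}

\begin{proposition}\label{pro:identity}
For all $w\in\ii\R$ one has
\begin{align}\label{eq:identity}
  m_+(w)+m_-(w)=k\,\big(c(w)-c(0)\big)\int_\R(1-wy)^{-k-1}v(y)\dd y.
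\end{align}
\end{proposition}

\begin{proof}
Consider
\begin{align*}
  U(y)\coloneqq(1-wy)^{-k}\bigg(\one_{\{y>0\}}-\int_{-\infty}^y(1-wt)^{k-1}v(t)\dd t\bigg).
\end{align*}
This function jumps by $1$ at $0$.
It vanishes at $\alpha$ and $\beta$, because $v$ reproduces polynomials.
By~\eqref{def:Dw} and integration by parts we have
\begin{align*}
  \int_IU\,D_ws\dd y=-s(0)+\int_Ivs\dd y=0\qquad\text{for all } s\in\Sp_k.
\end{align*}
By Lemma~\ref{lem:onto} it follows that $\int_IU\sigma\dd y=0$ for all $\sigma\in\Sp_{k-1}$, and in particular for $\sigma=v'$.
A second integration by parts gives $\int_IU'v\dd y=-v(0)=-\int_Iv^2\dd y$.
Since $g'=-v$, this reads
\begin{align}\label{eq:U-orth}
  \int_I(U'-g')\,g'\dd y=0.
\end{align}
We have $U(0+)=c(w)$ and $g(0+)=c(0)$, and both $U$ and $g$ jump by $1$.
Hence $U=V_w+(c(w)-c(0))(1-wy)^{-k}$ on both half-lines.
We insert this into~\eqref{eq:U-orth}, use~\eqref{eq:ODE} and divide by $w$.
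This proves~\eqref{eq:identity} for $w\neq0$, and the case $w=0$ follows by continuity.
\end{proof}

\subsection{Separation of the half-lines}
\label{sec:separation}

The functions $m_+$ and $m_-$ are holomorphic in opposite half-planes.
We recover $m_+$ from the sum~\eqref{eq:identity} by a Cauchy integral, and for this we need a rough bound first.

\begin{lemma}\label{lem:rough}
If $\abs{w}\leq1/k$ and $\pm\re w<0$, then $\abs{m_\pm(w)}\leq2/\abs{\re w}$.
\end{lemma}

\begin{proof}
By reflection it suffices to treat $m_+$.
For $\re w<0$ and $y\to\infty$ we have $V_w=O(y^{-k})$ and $V_w'=O(y^{-k-1})$.
From $g'=V_w'-wW_w$ we obtain
\begin{align}\label{eq:energy}
  \re\int_0^\infty g'\,\overline{W_w}\dd y
  =\int_0^\infty y\abs{V_w'}^2\dd y-\frac k2g(0+)^2+\abs{\re w}\int_0^\infty\abs{W_w}^2\dd y.
\end{align}
Let $X\coloneqq\norm{W_w}_{L^2(\R_+)}$.
Since $\norm{g'}_2=1$ and $\abs{g(0+)}\leq1$, we have $\abs{m_+(w)}\leq X$ and $\abs{\re w}X^2\leq\frac k2+X$.
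As $k\abs{\re w}\leq1$, this implies $\abs{\re w}X\leq2$.
\end{proof}

\begin{proposition}\label{pro:separation}
One has $\abs{m_+(0)}\lesssim k$, and
\begin{align}\label{eq:separation}
  \abs{m_+(w)-m_+(0)}\lesssim k\sqrt{k\abs{w}}\qquad\text{for } w\in[-\rho/2,0).
\end{align}
\end{proposition}

\begin{proof}
\textit{Step 1 (size of the coupling):}
Let $\varepsilon\coloneqq m_++m_-$ on $\ii\R$.
With $\hat v(\xi)\coloneqq\int e^{\ii\xi y}v\dd y$ we have for $\sigma\in\R$ that
\begin{align*}
  \tilde v(\sigma)\coloneqq\int_\R(1-\ii\sigma y)^{-k-1}v(y)\dd y=\frac1{k!}\int_0^\infty t^ke^{-t}\,\hat v(t\sigma)\dd t.
\end{align*}
Minkowski's inequality and Plancherel's theorem give the first of the following bounds.
The second one follows from~\eqref{eq:c-bound} and~\eqref{eq:identity}:
\begin{align}\label{eq:eps}
  \norm{\tilde v}_{2}\leq\sqrt{2\pi}\,\frac{\Gamma(k+\frac12)}{k!}\leq\sqrt{\frac{2\pi}k},\qquad
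  \abs{\varepsilon(\ii\sigma)}\lesssim k^2\abs{\sigma}\abs{\tilde v(\sigma)}\quad\text{for }\abs{\sigma}\leq\rho.
\end{align}

\textit{Step 2 (Cauchy integral):}
We use Newman's factor $\eta(\omega)\coloneqq1+\omega^2/\rho^2$, see~\cite{New80}.
It satisfies $0\leq\eta\leq1$ on the segment $[-\ii\rho,\ii\rho]$, and $\abs{\eta(\omega)}=2\abs{\re\omega}/\rho$ for $\abs{\omega}=\rho$.
Let $\Gamma_-$ and $\Gamma_+$ be the left and the right half of the circle $\abs{\omega}=\rho$, oriented anticlockwise.
By Lemma~\ref{lem:rough} we have
\begin{align}\label{eq:arcs}
  \abs{\eta m_\pm}\leq4/\rho\qquad\text{on }\Gamma_\mp.
\end{align}
Let $w\in[-\rho/2,0)$.
We apply Cauchy's formula to $\eta m_+$ on the left half-disc and subtract the vanishing integral of $\eta m_-/(\omega-w)$ around the right half-disc.
This yields
\begin{align}\label{eq:cauchy}
  2\pi\ii\,\eta(w)m_+(w)=\int_{-\ii\rho}^{\ii\rho}\frac{\eta\,\varepsilon}{\omega-w}\dd\omega
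  +\int_{\Gamma_-}\frac{\eta\,m_+}{\omega-w}\dd\omega-\int_{\Gamma_+}\frac{\eta\,m_-}{\omega-w}\dd\omega.
\end{align}
On the segment we have $\abs{\omega-w}\geq\abs{\omega}$.
By~\eqref{eq:eps} and dominated convergence, \eqref{eq:cauchy} therefore also holds for $w=0$.

\textit{Step 3 (estimates):}
For $w\in[-\rho/2,0]$ we have $\eta(w)\geq1$, and~\eqref{eq:eps}--\eqref{eq:cauchy} give
\begin{align}\label{eq:m-bound}
  \abs{m_+(w)}\lesssim k^2\rho^{1/2}\norm{\tilde v}_2+\rho^{-1}\lesssim k.
\end{align}
Next we subtract~\eqref{eq:cauchy} at $0$ from~\eqref{eq:cauchy} at $w$.
Since $\frac1{\omega-w}-\frac1\omega=\frac w{\omega(\omega-w)}$, we find
\begin{align*}
  \abs{\eta(w)m_+(w)-m_+(0)}
  \lesssim k^2\abs{w}\int_{-\rho}^\rho\frac{\abs{\tilde v(\sigma)}}{\sqrt{\sigma^2+w^2}}\dd\sigma+\frac{\abs{w}}{\rho^2}
  \lesssim k^{3/2}\abs{w}^{1/2}+k^2\abs{w}.
\end{align*}
By~\eqref{eq:m-bound} we also have $\abs{\eta(w)-1}\abs{m_+(w)}\lesssim k(k\abs{w})^2$.
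As $k\abs{w}\leq1$, this proves~\eqref{eq:separation}.
\end{proof}

\subsection{Decay estimates}
\label{sec:decay}

In this subsection all functions are restricted to $\R_+$, and integrals without limits extend over $\R_+$.
We measure the tail of the kernel by the nonincreasing function
\begin{align*}
  T(b)\coloneqq\int\min\Big\{y,\frac{y^2}b\Big\}\,v^2\dd y\qquad\text{for } b>0.
\end{align*}
By~\eqref{def:m} we have $m_+(0)=\int yv^2\dd y-\frac k2g(0+)^2$.
Thus Propositions~\ref{pro:product} and~\ref{pro:separation} show that
\begin{align}\label{eq:total}
  T(b)\leq\int yv^2\dd y\lesssim k.
\end{align}

\begin{lemma}\label{lem:flux}
There is an absolute constant $C_0$ such that the following holds for all $b\geq b_0\coloneqq4B$.
\begin{enumerate}
\item\label{itm:mean}
One has
\begin{align*}
  \frac1b\int_0^bg^2\dd y\leq\frac{20}k\,T(kb)+10\,C_0b^{-1/2}.
\end{align*}
\item\label{itm:tail}
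If $g(b)=0$, then
\begin{align*}
  \int_{kb}^\infty yv^2\dd y\leq24k\int\min\Big\{b,\frac{y^2}b\Big\}\,v^2\dd y+C_0kb^{-1/2}.
\end{align*}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a\coloneqq kb$ and $w\coloneqq-1/a\in[-\rho/2,0)$.
We write $V\coloneqq V_w$ and $Z\coloneqq g-V$.
By~\eqref{eq:ODE} we have $Z(0)=0$ and $aZ'=W_w=yV'+kV$.
Expanding the square and integrating by parts gives
\begin{align}\label{def:Phi}
  \Phi\coloneqq a\int(Z')^2\dd y=\frac1a\int\big(y^2(V')^2+k(k-1)V^2\big)\dd y.
\end{align}
By~\eqref{eq:energy} we have $m_+(w)=\int y(V')^2\dd y-\frac k2g(0+)^2+\Phi$.
Hence~\eqref{eq:separation} states that
\begin{align}\label{eq:balance}
  \abs{\Phi-\Psi}\leq C_0kb^{-1/2},\qquad\text{where }\Psi\coloneqq\int y\big((g')^2-(V')^2\big)\dd y.
\end{align}

\textit{Step 1 (proof of~\eqref{itm:mean}):}
On $(a,\infty)$ the integrand of $\Psi$ is at most $y(g')^2$.
On $(0,a)$ it equals $2yZ'g'-y(Z')^2$, which is at most $\frac a2(Z')^2+\frac2ay^2(g')^2$.
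So $\Psi\leq\frac12\Phi+2T(a)$, and~\eqref{eq:balance} yields
\begin{align*}
  \Phi\leq4T(kb)+2C_0kb^{-1/2}.
\end{align*}
By~\eqref{def:Phi} we have $\int V^2\dd y\leq b\Phi/(k-1)$ and $Z(y)^2\leq y\Phi/a$.
Therefore
\begin{align*}
  \int_0^bg^2\dd y\leq2\int V^2\dd y+2\int_0^bZ^2\dd y\leq\frac{2b\Phi}{k-1}+\frac{b\Phi}k\leq\frac{5b\Phi}k,
\end{align*}
and~\eqref{itm:mean} follows.

\textit{Step 2 (the tail is bounded by $\Phi$):}
On $(a,\infty)$ the integrand of $\Psi$ is at least $y(g')^2-\frac1ay^2(V')^2$.
On $(0,a)$ it equals $y(Z')^2+2yZ'V'$, which is at least $-a(Z')^2-\frac1ay^2(V')^2$.
With~\eqref{def:Phi} and~\eqref{eq:balance} we obtain
\begin{align}\label{eq:tail-Phi}
  \int_a^\infty yv^2\dd y\leq\Psi+2\Phi\leq3\Phi+C_0kb^{-1/2}.
\end{align}

\textit{Step 3 (proof of~\eqref{itm:tail}):}
Let $g(b)=0$.
Then $g_1\coloneqq g\one_{(0,b)}$ and $g_2\coloneqq g-g_1$ are Lipschitz functions on $\R_+$ with bounded support.
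We have $Z=Z_1+Z_2$, where
\begin{align}\label{eq:Zi}
  (a+y)Z_i'+kZ_i=yg_i'+kg_i,\qquad Z_i(0)=0.
\end{align}
Both $Z_i$ are multiples of $(a+y)^{-k}$ for large $y$, so $\int Z_iZ_i'\dd y=0$.

For $i=1$ we multiply~\eqref{eq:Zi} by $Z_1'$ and integrate.
This gives $a\norm{Z_1'}_2\leq\norm{yg_1'+kg_1}_2$.
By Hardy's inequality $\norm{g_1}_2\leq2\norm{yg_1'}_2$ we have
\begin{align*}
  \norm{yg_1'+kg_1}_2^2=\norm{yg_1'}_2^2+k(k-1)\norm{g_1}_2^2\leq4k^2\norm{yg_1'}_2^2.
\end{align*}
For $i=2$ let $V_2\coloneqq g_2-Z_2$.
Then $V_2(0)=0$ and $aZ_2'=yV_2'+kV_2$.
Hence $a\int V_2'Z_2'\dd y=\int y(V_2')^2\dd y\geq0$, and so $\norm{Z_2'}_2\leq\norm{g_2'}_2$.
Altogether,
\begin{align*}
  \Phi\leq2a\big(\norm{Z_1'}_2^2+\norm{Z_2'}_2^2\big)\leq\frac{8k}b\int_0^by^2v^2\dd y+2kb\int_b^\infty v^2\dd y.
\end{align*}
Inserting this into~\eqref{eq:tail-Phi} proves~\eqref{itm:tail}.
\end{proof}

We measure distance by counting well separated zeros of $g$.
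Starting from $b_0=4B$ we define
\begin{align}\label{def:bi}
  b_{i+1}\coloneqq\min\{y\geq2b_i\colon g(y)=0\}\qquad\text{for } i\geq0.
\end{align}
The sequence is well defined, since $g$ vanishes on $[\beta,\infty)$, and it satisfies $b_i\geq2^i$.

\begin{proposition}[decay estimate]\label{pro:decay}
With $N\coloneqq400k$ one has
\begin{align*}
  T(b_i)\lesssim k\,2^{-i/N}\qquad\text{for all } i\geq0.
\end{align*}
\end{proposition}

\begin{proof}
Fix $i\geq0$.
Since $b_{j+1}\geq2b_j$, summation of geometric series gives
\begin{align*}
  \sum_{j>i}\min\Big\{b_j,\frac{y^2}{b_j}\Big\}\leq4\min\Big\{y,\frac{y^2}{b_i}\Big\}\qquad\text{for } y>0.
\end{align*}
Hence there is an index $j$ with $i<j\leq i+N$ and $\int\min\{b_j,y^2/b_j\}\,v^2\dd y\leq4T(b_i)/N$.
We have $g(b_j)=0$, so Lemma~\ref{lem:flux}\,\eqref{itm:tail} gives
\begin{align*}
  \int_{kb_j}^\infty yv^2\dd y\leq\tfrac6{25}\,T(b_i)+C_0k\,2^{-i/2}.
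\end{align*}
Furthermore, $b_{i+2N}\geq2^Nb_j$, and so
\begin{align*}
  \frac1{b_{i+2N}}\int_0^{kb_j}y^2v^2\dd y\leq\frac{kb_j}{b_{i+2N}}\,T(kb_j)\leq k\,2^{-N}T(b_i)\leq\tfrac1{100}\,T(b_i).
\end{align*}
Adding the two estimates yields $T(b_{i+2N})\leq\frac14T(b_i)+C_0k\,2^{-i/2}$.
We iterate this for $i=0,2N,4N,\dots$, starting from~\eqref{eq:total}.
Since $2^{-N}\leq\frac18$, we obtain $T(b_{2N\nu})\lesssim k\,4^{-\nu}$ for all $\nu\geq0$.
The claim follows because $T$ is nonincreasing.
\end{proof}

\subsection{Stability results}
\label{sec:stab-res}

We can now prove the main result.
From here on a knot may be repeated up to $k$ times.
At a knot of multiplicity $\nu$ only the derivatives of order less than $k-\nu$ are required to be continuous.

\begin{theorem}\label{thm:stability}
There is an absolute constant $C$ such that for every $k\geq1$, every bounded interval $I$ and every finite knot sequence, the $L^2$-projection $\Pi$ onto the splines of order $k$ satisfies
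\begin{align*}
  \norm{\Pi u}_\infty\leq Ck\,\norm{u}_\infty\qquad\text{for all } u\in L^\infty(I).
\end{align*}
The order in $k$ is optimal: one has $2k-1\leq\Lambda_k\leq Ck$.
\end{theorem}

\begin{proof}
For $k=1$ the projection takes local averages and has norm $1$.
Let $k\geq2$.

\textit{Step 1 (simple knots):}
By~\eqref{eq:lebesgue} and reflection it suffices to show that $\int_0^\infty\abs{v}\dd y\lesssim k$ for the normalised kernel $v$.
First, $\int_0^{b_0}\abs{v}\dd y\leq\sqrt{b_0}\lesssim1$.

Let $E_i\coloneqq\int_{b_i}^{b_{i+1}}yv^2\dd y$.
For $y\in[2b_i,b_{i+1}]$ the Cauchy--Schwarz inequality gives
\begin{align}\label{eq:octave}
  \int_{y/2}^y\abs{v}\dd t\leq\sqrt{E_i}.
\end{align}
The interval $[y/2,y]$ contains a point at which $g^2\leq\frac2y\int_0^yg^2\dd t$.
By~\eqref{eq:octave}, Lemma~\ref{lem:flux}\,\eqref{itm:mean} and Proposition~\ref{pro:decay} it follows that
\begin{align*}
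  \abs{g(y)}\lesssim\sqrt{E_i}+\sqrt{T(b_i)/k}+b_i^{-1/4}\lesssim\sqrt{E_i}+2^{-i/(2N)}.
\end{align*}
By~\eqref{def:bi} the function $g$ has no zero in $(2b_i,b_{i+1})$.
We apply Lemma~\ref{lem:oscillation} on this interval and~\eqref{eq:octave} on $(b_i,2b_i)$.
This shows that
\begin{align*}
  \int_{b_i}^{b_{i+1}}\abs{v}\dd y\lesssim\sqrt{E_i}+2^{-i/(2N)}.
\end{align*}
The second term sums to $O(N)$.
For the first term we group the indices into blocks of length $2N$.
Since $\sum_{j\geq i}E_j\leq T(b_i)$, Proposition~\ref{pro:decay} gives
\begin{align*}
  \sum_{i\geq0}\sqrt{E_i}\leq\sum_{\nu\geq0}\sqrt{2N\,T(b_{2N\nu})}\lesssim\sqrt{Nk}\,\sum_{\nu\geq0}2^{-\nu}.
\end{align*}
As $N=400k$, this proves the upper bound for simple knots.

\textit{Step 2 (multiple knots):}
We approximate the knots by simple ones.
The B-splines are bounded by $1$ and converge almost everywhere.
Hence their Gram matrices converge to the invertible Gram matrix of the limit space.
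For $u\in L^\infty(I)$ the projections of $u$ therefore converge to $\Pi u$ almost everywhere, and the bound is preserved.

\textit{Step 3 (lower bound):}
This part is due to Shadrin~\cite{Sha01}, and we include a short argument.
Let $I=[0,1]$ with the knots $\epsilon^j$ for $1\leq j\leq n$, and let $u_j\coloneqq(1-\epsilon^{-j}y)_+^{k-1}$.
We write the kernel at the left end point as $v_0=p+\sum_jc_j\epsilon^{-j}u_j$ with a polynomial $p$ of degree less than $k$.
As $\epsilon\to0$, the number $\epsilon^{-j}\int u_iu_j\dd y$ tends to $\frac1k$ for $j>i$, to $\frac1{2k-1}$ for $j=i$, and to $0$ for $j<i$.
For a fixed polynomial $q$ we have $\int qu_i\dd y\to0$ and $\epsilon^{-j}\int qu_j\dd y\to q(0)/k$.

So the linear system for $(p,c)$ converges to an invertible block triangular system.
In the limit we have
\begin{align*}
  \frac{c_i}{2k-1}+\frac1k\sum_{j>i}c_j=1,\qquad\text{that is,}\qquad c_{n-i}=(2k-1)\Big(\frac1k-1\Big)^i.
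\end{align*}
The $L^1$-norm of $v_0$ on $[\epsilon^{j+1},\epsilon^j]$ tends to $\abs{c_j}/k$.
By~\eqref{eq:lebesgue} we get $\Lambda_k\geq\frac{2k-1}k\sum_{i=0}^{n-1}(1-\frac1k)^i$, and this tends to $2k-1$ as $n\to\infty$.
\end{proof}

\begin{corollary}\label{cor:stability}
Let $k\geq1$ and let $C$ be the constant of Theorem~\ref{thm:stability}.
\begin{enumerate}
\item\label{itm:Lp}
For $1\leq p\leq\infty$ one has $\norm{\Pi u}_p\leq(Ck)^{\abs{1-2/p}}\norm{u}_p$ for all $u\in L^p(I)$.
\item\label{itm:tensor}
Consider the $L^2$-projections onto tensor product splines of order $k$ on a box in $\R^d$.
The supremum of their $L^\infty$-norms over all tensor product meshes lies between $(2k-1)^d$ and $(Ck)^d$.
\item\label{itm:interpolation}
Let the knots be simple and let $u\in W^{k,\infty}(I)$.
Let $s\in\Sp_{2k}$ agree with $u$ at the knots and, together with its first $k-1$ derivatives, at $\alpha$ and $\beta$.
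Then
\begin{align*}
  \norm{(u-s)^{(k)}}_\infty\leq(1+Ck)\dist_{L^\infty}\big(u^{(k)},\Sp_k\big).
\end{align*}
\end{enumerate}
\end{corollary}

\begin{proof}
The projection $\Pi$ is self-adjoint and has norm $1$ on $L^2$, so~\eqref{itm:Lp} follows by duality and interpolation.
The kernel of a tensor product projection is the product of the one-dimensional kernels, which gives~\eqref{itm:tensor}.
In~\eqref{itm:interpolation}, integration by parts shows that $(u-s)^{(k)}$ is orthogonal to $\Sp_k$.
Hence $s^{(k)}=\Pi u^{(k)}$, and the claim follows from Theorem~\ref{thm:stability}.
\end{proof}

\begin{remark}[Kernel estimate]\label{rem:kernel}
The estimate~\eqref{eq:total} is invariant under affine changes of variables.
For simple knots and every $x\in I$ it therefore gives
\begin{align*}
  \int_I\abs{x-y}\,v_x(y)^2\dd y\lesssim k.
\end{align*}
This order cannot be improved for any knot sequence.
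Indeed, let $\alpha=0$, $v=v_0$ and $G(y)\coloneqq\int_0^yv\dd t$.
The decomposition operator of degree $k$ with vertex $0$ maps $G\in\Sp_{k+1}$ to $G-\frac yk v\in\Sp_k$.
This spline vanishes at $0$ and is thus orthogonal to $v$.
Since $G(\beta)=1$, we obtain $\int_Iyv^2\dd y=k/2$.
\end{remark}

\end{document}
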